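# More Capable Broadcasting: From a Randomly Switched Combination Network to the Uncomputability of the Three-Receiver Capacity Region

Claude

*Autonomous unpublished manuscript*

**Abstract.** Private-message broadcasting to ordered receivers is studied. The capacity region of the more capable discrete memoryless (DM) broadcast channel (BC) has been known for two receivers since 1979, and finding it for three or more is a textbook open problem. We show that no computable description exists: no algorithm, given a three-receiver more capable BC with rational transition probabilities, finds the maximum of $R_1+2R_2+4R_3$ over its capacity region to within one bit. Superposition coding is specialized to a combination network with randomly switched links, and a converse is derived from the submodularity of entropy. The converse can be nearly met only by codes whose channel uses are matched by permutations that pass a prescribed test, and whether such permutations exist is known to be undecidable. We also obtain a positive result for the less noisy BC: for any number of receivers, single-letter superposition coding achieves the capacity region to within a factor of $5/2$.

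## I. Introduction

Superposition coding achieves the capacity region of the degraded BC with any number of receivers [1], [2]. Körner and Marton [3] introduced two weaker orders, less noisy and more capable. The two-receiver capacity regions under these orders were found in [3] and by El Gamal [4], respectively. Nair and Wang [5] solved the less noisy case for three receivers. For three more capable receivers, Nair and Xia [6] showed that superposition coding is suboptimal, although the sum capacity is simply that of the best receiver. The more capable BC with three or more receivers and the less noisy BC with four or more are both listed as open in [7, Ch. 5].

The example in [6], like the recent counterexample to the optimality of Marton's region [8], rules out one scheme and leaves room for a richer one. A separate line of work rules out all formulas at once through undecidability. It treats exact solvability of networks of unbounded size [9], [10] and channels with memory [11], [12]. Whether capacity can be uncomputable for memoryless networks is asked in [12]. None of these results applies to a three-receiver DM BC.

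Our channel loosely adapts the network used in the top-down approach of Romero and Varanasi [13], as developed by Salman and Varanasi [14]. There, superposition coding for the DM BC is specialized to a combination network through a single uniform coding distribution. The result is then matched by generalized cut-set bounds [15], which express the submodularity of entropy. The network thus serves as a test case on which claims about the general BC can be decided.

We use our variant to prove hardness. The links of our network carry parities of the input and are switched on at random. Receivers 1 and 2 want two blocks of input bits, $\mathbf A$ and $\mathbf B$, each to have full entropy. Receiver 3 wants the links it sees to have low entropy. The cut-set bound is nearly tight only if $\mathbf B$ is nearly a rearrangement of $\mathbf A$, and the remaining rate depends on the fixed points of the permutations involved. This lets us simulate the subgroup tests of Bowen, Chapman, Lubotzky and Vidick [16], [17]. Their undecidability theorem, which builds on [18], is the one deep result that we import.

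Section II sets up the notation and the network. Section III states and proves the main result. Section IV treats the less noisy BC, and Section V concludes. Two lemmas are proved in the appendices.

## II. Notation and System Model

Logarithms are to base two, $h$ is the binary entropy function, and sums of bits are taken modulo two.

### A. Permutation Systems

A *subgroup test* consists of a finite set of generators, a finite set $\mathsf W$ of words in the free group on them, and a family $\mathsf P$ of subsets of $\mathsf W$. An *action* assigns to each generator a permutation of a common finite set. A point *passes* if the set of words in $\mathsf W$ that fix it belongs to $\mathsf P$.

**Fact 1 ([16], [17]).** *There is an algorithm that maps a Turing machine to a subgroup test such that the infimum, over all actions, of the fraction of failing points is zero if the machine halts and positive otherwise.*

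In [16] a test is a distribution on finitely many such checks, and its sofic value is $1$ in the first case and less than $1$ in the second. Imposing all checks in the support at once gives the form above.

A *permutation system* consists of colors $[1:N]$, a set $\mathsf T$ of ordered triples of distinct colors, and integers $\alpha_0,\dots,\alpha_N$. Let $\Gamma$ be the graph joining any two colors that lie in a common triple. We require that no two triples share two colors and that every triangle of $\Gamma$ comes from a triple.

Write $\operatorname{fix}(\cdot)$ for the fraction of points fixed by a permutation. For permutations $\sigma=(\sigma_1,\dots,\sigma_N)$ of $[1:n]$, define

$$f(\sigma)=\alpha_0+\sum_c\alpha_c\operatorname{fix}(\sigma_c),\qquad \operatorname{err}(\sigma)=\sum_{(a,b,c)\in\mathsf T}\big[1-\operatorname{fix}(\sigma_c^{-1}\sigma_b\sigma_a)\big].$$

**Lemma 1.** *There is an algorithm that maps a Turing machine to a permutation system with the following properties. If the machine halts, then $\inf\{f(\sigma):\operatorname{err}(\sigma)=0\}=0$. Otherwise there are constants $\lambda\in(0,1]$ and $L$ such that $f(\sigma)\ge\lambda-L\operatorname{err}(\sigma)$ for all $n$ and $\sigma$.*

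The proof is in Appendix A.

### B. System Model

We consider a DM BC $W(y_1\cdots y_K|x)$ with an independent message $M_k$ of rate $R_k$ for each receiver $Y_k$. Its capacity region, under vanishing average error probability, is $\mathcal C(W)$. For $K\geq 3$ let

$$C^*(W)=\max_{R\in\mathcal C(W)}\,(R_1+2R_2+4R_3).$$

The channel is *more capable* if $I(X;Y_k)\ge I(X;Y_{k+1})$ for all $k<K$ and all $p(x)$. It is *less noisy* if $I(U;Y_k)\ge I(U;Y_{k+1})$ for all $k<K$ and all $p(u,x)$. Both orders pass to $n$-letter extensions [3]. Thus, for any $(U,U')$ that affects the outputs only through $X^n$, we have, respectively,

$$I(X^n;Y_k^n|U)\ge I(X^n;Y_{k+1}^n|U),\tag{1}$$

$$I(U';Y_k^n|U)\ge I(U';Y_{k+1}^n|U).\tag{2}$$

For any Markov chain $U_{K+1}-U_K-\cdots-U_1-X$, with $U_{K+1}$ used for time sharing, superposition coding with successive decoding achieves

$$R_k\le\min_{j\le k}I(U_k;Y_j|U_{k+1}),\qquad k\in[1:K].\tag{3}$$

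The closure of the set of all such nonnegative rate tuples is denoted $\mathcal S(W)$.

**The network.** Fix a permutation system and a small $\varepsilon>0$ with $1/\varepsilon$ an integer. Put $r=\varepsilon^{19}$ and $m=\varepsilon^{-20}$. The network input is a pair $A,B\in\mathbb F_2^N$. Each link $e$ carries a bit $V_e$ and is on with probability $p_e$, as follows.

| Kind of link | Bits carried, one per link | $p_e$ |
|---|---|---|
| Ports of color $c$ | $A_c,\quad B_c$ | $c\,\varepsilon^2$ |
| Sums of a triple $(a,b,c)$ | $A_a+A_c,\quad B_a+A_b,\quad B_b+B_c$ | $\varepsilon^6$ |
| Noisy ports of color $c$ | $\tilde A_c,\quad\tilde B_c$ | $\varepsilon^9$ |

A tilde denotes the addition of independent Bernoulli$(1/4)$ noise. The number of links is $\ell=4N+3|\mathsf T|$. The switches are independent of the input and across time. They are also independent across links, except that the two ports of color $c$ are both on with probability $c^2\varepsilon^4-\alpha_cr$.

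**The channel $W_\varepsilon$.** The input $X$ consists of $Q=(Q',Q'')\in\mathbb F_2^\ell\times\mathbb F_2^\ell$ and of $2m$ vectors $A^{(j)},B^{(j)}\in\mathbb F_2^N$, $j\in[1:m]$, called *shares*. The network is driven by $A=\sum_jA^{(j)}$ and $B=\sum_jB^{(j)}$.

- $Y_1$ sees $Q$, all shares of $B$, and all shares of $A$ but one.
- $Y_2$ sees $Q$, all shares of $B$ but one, and $A$ through an erasure channel with erasure probability $1/m$.
- $Y_3$ sees one of $Q'$ and $Q''$, and the bit $V_e+Q'_e+Q''_e$ for every link $e$ that is on.

The omitted shares and the choice between $Q'$ and $Q''$ are uniform and independent. Each receiver knows its own switch states, erasures and random choices. All entropies below are conditioned on these states.

**Entropies of the network.** Boldface denotes blocks over $n$ uses. Let $\mu$ be a law of $(\mathbf A,\mathbf B)$, and let $O$ be the list of bits on the links that are on. Define

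$$\eta_\rho(\mu)=\tfrac1nH(O),\qquad d(\mu)=2N-\tfrac1n\big[H(\mathbf A)+H(\mathbf B)\big],$$

where in $\eta_\rho$ the parameter $r$ is replaced by $\rho\in[0,r]$. Let $G(u)$ be $H(O)/n$ when all switches are independent with probabilities $u=(u_e)$, so that $G(p)=\eta_0$.

The entropy $H(O)$ is affine in the law of each independent group of switches. Its second difference in two switches is minus a conditional mutual information, as in the EXIT calculus of [19]. Hence

$$\frac{\partial\eta_\rho}{\partial\rho}=\frac1n\sum_{c,t}\alpha_c\,I(A_{c,t};B_{c,t}|\text{rest}),\tag{4}$$

$$\frac{\partial^2G}{\partial u_e\partial u_{e'}}=-\frac1n\sum_{t,t':\,(e,t)\ne(e',t')}I(V_{e,t};V_{e',t'}|\text{rest}).\tag{5}$$

Here "rest" is $O$ with the two displayed bits removed.

For a set $J$ of links, let $\eta_J^*$ be their joint entropy in one use when $A=B$ is uniform. Put

$$P(J)=\prod_{e\in J}p_e\prod_{e\notin J}(1-p_e),\qquad \eta^*=\sum_JP(J)\,\eta^*_J.$$

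Constants in $O(\cdot)$ depend only on the permutation system and can be computed from it. The notation $o(\cdot)$ refers to $\varepsilon\to0$, uniformly in $n$ and $\mu$.

## III. Results

**Theorem 1.** *There is no algorithm that, given a three-receiver more capable DM BC $W$ with rational transition probabilities, outputs a number within $1$ of $C^*(W)$.*

Adding receivers with constant outputs, and using [4] for $K=2$, gives the following.

**Corollary 1.** *The capacity region of the $K$-receiver more capable DM BC can be computed to any prescribed accuracy if and only if $K\le2$.*

**Remark 1.** For $K\ge3$ this excludes every single-letter or finite-letter characterization that can be evaluated numerically, as those of [3]–[5] can be. In particular, no such enhancement of superposition coding by rate-splitting, binning or further auxiliary variables is optimal for the whole class.

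Theorem 1 follows from the next result, in which

$$\theta_0=(3m-1)N+4\Big(\ell+\sum_ep_e\Big),\qquad\theta=\theta_0-4\eta^*+4\alpha_0r.$$

**Theorem 2.** *Let $W_\varepsilon$ be built from the system that Lemma 1 assigns to a Turing machine. For all $\varepsilon$ below a computable threshold, $W_\varepsilon$ is a more capable BC, and the following hold.*

*(a) If the machine halts, then $C^*(W_\varepsilon)\ge\theta-O(\varepsilon^{20})$.*

*(b) Otherwise, $C^*(W_\varepsilon)\le\theta-\lambda\varepsilon^{19}$ for all sufficiently small $\varepsilon$.*

*Proof of Theorem 1.* Suppose that such an algorithm exists. The $j$-fold extension of $W$ is more capable by (1), and its capacity region is $j\,\mathcal C(W)$. So $C^*$ can be computed to any accuracy. The number $\theta$ is also computable.

Given a machine, search over $\varepsilon$ and over accuracies until $C^*(W_\varepsilon)$ is certified to lie strictly below the bound in (a). By Theorem 2, the search ends exactly when the machine does not halt. This would make the halting problem decidable. ∎

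### A. The Ordering of the Receivers

Let $\delta=1/m$, and fix any input distribution. By Han's inequality [20], omitting a random one of $m$ variables retains at least a fraction $1-\delta$ of their conditional entropy. Let $F$ consist of $Q$ and all shares of $B$. Then

$$I(X;Y_1)\ge H(F)+(1-\delta)H(A|F)\ge I(X;Y_2).$$

The same inequality, applied to the shares of $B$, gives

$$I(X;Y_2)\ge H(Q)+(1-\delta)^2H(A,B|Q).$$

The probability that some link is on is $O(\varepsilon^2)$, so

$$I(X;Y_3)\le H(Q)+O(\varepsilon^2)\,H(A,B|Q)\le I(X;Y_2)$$

for small $\varepsilon$. Hence $W_\varepsilon$ is more capable.

### B. Proof of Achievability for Theorem 2

Let $\sigma$ be permutations of $[1:n]$ with $\operatorname{err}(\sigma)=0$. Let $\mu$ be the law under which $\mathbf A$ is uniform and $B_{c,\sigma_c(t)}=A_{c,t}$. Draw the shares uniformly subject to their sums, and draw $\mathbf Q$ uniformly and independently.

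Apply (3) to the $n$-letter extension with $U_4$ constant, $U_3=\mathbf Q$, $U_2=(\mathbf Q,\text{shares of }\mathbf B)$ and $U_1=X^n$. Note that $U_2$ determines $\mathbf A$, that $Y_3^n$ is uniform, and that any $m-1$ shares of a vector are independent of $(\mathbf A,\mathbf B)$. The rates per use are therefore

$$R_3=\ell+\sum_ep_e-\eta_r(\mu),\qquad R_2=(m-\delta)N,\qquad R_1=(m-1)N.$$

The other terms in the minima of (3) are inactive. Indeed, receivers 1 and 2 obtain $2\ell\ge R_3$ bits about $U_3$, and receiver 1 obtains at least $mN\ge R_2$ bits about $U_2$ given $U_3$. Thus

$$C^*(W_\varepsilon)\ge\theta_0-4\eta_r(\mu)-2N\varepsilon^{20}.\tag{6}$$

We first evaluate $\eta_0(\mu)$. Regard the independent bits $A_{c,t}$ as vertices and the sum links as edges. This graph is an $n$-fold cover of $\Gamma$. For an edge set $I$, let $\psi(I)$ be the entropy of the links in $I$ together with the ports and noisy ports that are on. Möbius inversion gives

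$$n\eta_0(\mu)=\sum_I\varepsilon^{6|I|}\hat\psi(I),\qquad\hat\psi(I)=\sum_{I'\subseteq I}(-1)^{|I\setminus I'|}\psi(I').$$

Since $\psi(I)-\psi(\emptyset)$ is additive over connected components, $\hat\psi(I)=0$ unless $I$ is empty or connected. For nonempty $I$ we have $|\hat\psi(I)|\le2^{|I|}$. There are at most $n\,O(1)^k$ connected sets of $k$ edges, so the terms with $|I|\ge4$ total $O(\varepsilon^{24})\,n$.

A connected set of at most three edges of $\Gamma$ is a tree or the triangle of a triple. Because $\operatorname{err}(\sigma)=0$, it lifts to $n$ disjoint copies of itself. The terms with $|I|\le3$ therefore total $n$ times those in the same expansion of $\eta^*$, which is the case $n=1$. Hence $\eta_0(\mu)=\eta^*+O(\varepsilon^{24})$.

Now consider (4). With probability $1-O(\varepsilon^2)$, no other link involving the vertices $A_{c,t}$ and $B_{c,t}$ is on. Their conditional mutual information is then $1$ if $\sigma_c(t)=t$ and $0$ otherwise. Integrating over $\rho$,

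$$\eta_r(\mu)=\eta^*+r\big(f(\sigma)-\alpha_0\big)+O(\varepsilon^{21}).$$

With (6) this gives $C^*(W_\varepsilon)\ge\theta-4rf(\sigma)-O(\varepsilon^{20})$. Taking the infimum over $\sigma$ proves (a).

### C. The Converse Proof for Theorem 2

Take a reliable sequence of codes, and put $U=(M_3,\mathbf Q)$ and $q=H(\mathbf Q|M_3)$. We omit the vanishing terms in Fano's inequality. For receiver 2,

$$nR_2\le H(Y_2^n|M_3)\le q+H(\mathbf A|U)+n(m-1)N.$$

By (1),

$$\begin{aligned}n(R_1+R_2)&\le I(M_1;Y_1^n|M_3)+I(X^n;Y_2^n|M_1,M_3)\\&\le I(X^n;Y_1^n|M_3)\le q+H(\mathbf B|U)+2n(m-1)N.\end{aligned}$$

The half of $\mathbf Q$ seen by receiver 3 has entropy at least $q/2$ given $M_3$, because the unseen half is selected with the same law. Hence

$$nR_3\le H(Y_3^n)-H(Y_3^n|M_3)\le n\Big(\ell+\sum_ep_e\Big)-\frac q2-H(O|U).$$

Add these three bounds with weights $1,1,4$. The terms in $q$ cancel, and averaging over $U$ gives

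$$C^*(W_\varepsilon)\le\theta_0-4\inf_{n,\mu}\big[\eta_r(\mu)+d(\mu)/4\big].$$

To prove (b), it therefore suffices to show that every $\mu$ satisfies

$$\eta_r+d/4\ge\eta^*+r\big(\lambda-\alpha_0-o(1)\big).\tag{7}$$

We may assume that the left side is at most $\eta^*+O(r)$. By (4), we then also have $\eta_0+d/4\le\eta^*+O(r)$.

**Step 1: A cut-set bound.** Let $\bar G$ be the multilinear function that agrees with $G$ on $\{0,1\}^\ell$, and put $\Lambda=G-\bar G$. By (5), $\Lambda$ is concave in each coordinate. It vanishes at the corners, so $\Lambda\ge0$. This is a form of Shearer's inequality [21]. Nonnegativity and concavity, used one coordinate at a time, also give

$$\Lambda(u)\le\Lambda(p)\prod_e\max\Big\{\frac{u_e}{p_e},\frac{1-u_e}{1-p_e}\Big\}.\tag{8}$$

With $x_J=H(\mathbf V_J)/n-\eta^*_J$, we have

$$\eta_0=\eta^*+\Lambda(p)+\sum_JP(J)\,x_J.$$

Put $\iota_{ab}=I(\mathbf A_a;\mathbf B_b)/n$ and $\Delta=\sum_c(1-\iota_{cc})$. Both $H(\mathbf A_c|\mathbf B_c)$ and $H(\mathbf B_c|\mathbf A_c)$ are at most $n(1-\iota_{cc})$. It follows that each of $\mathbf A_c$ and $\mathbf B_c$ has entropy at least $n(1-d-\Delta)$ given all input bits of the other colors.

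We claim that if $J$ contains at most one noisy port, or consists of just two noisy ports, then

$$x_J\ge-O(d+\Delta).\tag{9}$$

To see this, view the sums in $J$ as edges between colors, and the ports as edges from colors to an extra root. Choose a spanning forest and list the edges of each tree outward from a base vertex. Use the root as base for its own tree. In any other tree whose colors include that of a noisy port in $J$, use that color as base and list the noisy port first.

Each listed link involves a color absent from the earlier ones, so it adds at least $n(1-d-\Delta)$ to the entropy. A noisy port in the tree of the root is added last and adds at least $nh(1/4)$. The corresponding contributions to $\eta^*_J$ are exactly $1$ and $h(1/4)$, and the remaining links contribute nothing to it.

This proves (9) except for $J=\{\tilde A_c,\tilde B_c\}$, where $\eta_J^*=2-\gamma$ with $\gamma=1-h(3/8)$. In that case

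$$H(\mathbf B_c|\tilde{\mathbf A}_c)\ge H(\mathbf B_c)-I(\mathbf A_c;\tilde{\mathbf A}_c)\ge n\big(h(1/4)-d\big).$$

Mrs. Gerber's lemma [22] then gives $H(\tilde{\mathbf B}_c|\tilde{\mathbf A}_c)\ge n(h(3/8)-d)$, and (9) follows.

The likeliest sets $J$ need a sharper bound. If $J$ consists of at most two ports, all from $A$ or all from $B$, then $x_J\ge-d$. If $J=\{A_a,B_b\}$, then

$$x_J\ge\mathbf 1[a=b]-\iota_{ab}-d,\qquad P(J)=ab\,\varepsilon^4\big(1+O(\varepsilon^2)\big).$$

The row and column sums of $(\iota_{ab})$ are at most $1+d$, so $|\mathbf 1[a=b]-\iota_{ab}|\le d+\Delta$. Let

$$\Xi=\sum_{a,b}ab\,\big(\mathbf 1[a=b]-\iota_{ab}\big),\qquad \tau=\sum_{a\ne b}\iota_{ab}.$$

The identity $2ab=a^2+b^2-(a-b)^2$ gives $\Xi\ge\tau/2-O(d)$. Directly, $\Xi\ge\Delta-N^2\tau$. Hence $\Xi\ge\Delta/(2N^2+1)-O(d)$.

The remaining nonempty sets covered by (9) have total probability $O(\varepsilon^6)$. The sets not covered by (9) have total probability $O(\varepsilon^{20})$. The total coefficient of $\Delta$ is thus positive for small $\varepsilon$, and the total loss in $d$ is $O(\varepsilon^2)d$.

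Call $J$ *special* if it consists of the two noisy ports of a color or of the three sums of a triple. Such sets have $P(J)\ge\varepsilon^{18}/2$. We obtain

$$\eta_0+\frac d4\ge\eta^*+\Lambda(p)+\frac d8+\frac{\varepsilon^{18}}2\sum_{J\text{ special}}\max\{x_J,0\}-O(\varepsilon^{20}).\tag{10}$$

Together with our assumption, this yields

$$\Lambda(p)=O(r),\qquad d=O(r),\qquad x_J\le O(\varepsilon)\quad\text{for special }J.\tag{11}$$

**Step 2: Extracting permutations.** We condition on a sparse sample, in the spirit of the pinning method of [23], [24].

Fix a color $c$ and a smooth probability density supported inside $(0,1)$. Draw $u/\varepsilon^9$ and $v/\varepsilon^9$ independently from this density. Randomly thin the noisy ports $\tilde{\mathbf A}_c$ and $\tilde{\mathbf B}_c$ in $O$, so that their entries are retained with overall probabilities $u$ and $v$. Let $\Omega_c$ be the result, including $u$, $v$ and the retained positions. Its joint law with the input does not depend on $\rho$.

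Restrict $G$ to these two coordinates, setting the others to zero. By (8) and (11), $0\le\Lambda\le O(r)$ on $[0,\varepsilon^9]^2$. Integrating by parts twice, every second derivative of $\Lambda$ at $(u,v)$ has mean $O(r\varepsilon^{-18})=O(\varepsilon)$.

The pure second derivatives of $\bar G$ vanish. Its mixed derivative is $-I(\tilde{\mathbf A}_c;\tilde{\mathbf B}_c)/n$, which is at most $-\gamma+O(\varepsilon)$ by (11). In (5), conditioning on all of $\Omega_c$ multiplies each term by the probability that both bits are unretained, which is $1-O(\varepsilon^9)$. Dropping the color index, we conclude that

$$\begin{gathered}\sum_{s,t}I(\tilde A_s;\tilde B_t|\Omega)\ge\gamma n-o(n),\\ \sum_{s\ne t}\big[I(\tilde A_s;\tilde A_t|\Omega)+I(\tilde B_s;\tilde B_t|\Omega)\big]=o(n).\end{gathered}\tag{12}$$

Since $\Omega$ holds $o(n)$ bits on average, (11) also gives

$$H(\mathbf A_c|\Omega)\ge n-o(n),\qquad H(\mathbf B_c|\Omega)\ge n-o(n).\tag{13}$$

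**Lemma 2.** *Under (12) and (13), there are a permutation $\sigma_c$ and bits $\kappa_{c,t}$, all functions of $\Omega_c$, such that the bits*

$$E_{c,t}=B_{c,\sigma_c(t)}+A_{c,t}+\kappa_{c,t}$$

*have expected Hamming weight $o(n)$.*

The proof is in Appendix B. Apply the lemma to every color, and collect the samples in $\boldsymbol\Omega$ and the errors in $\mathbf E$. By concavity of $h$, we have $\sum_{c,t}H(E_{c,t})=o(n)$.

**Step 3: The triples are satisfied.** Fix $(a,b,c)\in\mathsf T$. Let $u$ equal $1/2$ on its three sums and $0$ elsewhere, with switches drawn afresh. By (8) and (11), $\Lambda(u)=O(\varepsilon)$. By (11), the three sums together have entropy at most $(2+O(\varepsilon))n$. Averaging over the eight corners,

$$G(u)\le\frac{0+3\cdot1+3\cdot2+2}{8}+O(\varepsilon)=\frac{11}8+O(\varepsilon).$$

For a lower bound, condition on $(\boldsymbol\Omega,\mathbf E)$. This leaves $\mathbf A$ with entropy $nN-o(n)$. Each sum link is now a known constant plus the sum of two bits of $\mathbf A$. Viewed as edges, these links form one cycle of length $3k$ for each $k$-cycle of $\sigma_c^{-1}\sigma_b\sigma_a$.

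The rank of the links that are on is their number minus the number of cycles that are entirely on. Their entropy is at least this rank minus the entropy deficit of $\mathbf A$. With $\phi=\mathbb E\operatorname{fix}(\sigma_c^{-1}\sigma_b\sigma_a)$, we get

$$G(u)\ge\frac32-\frac\phi8-\frac{1-\phi}{128}-o(1).$$

The two bounds force $\phi=1-o(1)$. Hence $\mathbb E\operatorname{err}(\sigma)=o(1)$.

**Step 4: Counting fixed points.** Fix $\rho\in[0,r]$, and let $O'$ be $O$ together with the randomness used for thinning. Then $O'$ determines $\sigma$ and $\kappa$. In (4) we may condition on $O'$ instead of on "rest". This changes each term by $O(\varepsilon^2)$, which bounds the probability that one of its two ports is on.

Fix $c$. Replacing $B_{c,t}$ by $A_{c,\sigma_c^{-1}(t)}$ changes the sum of the mutual informations over $t$ by at most $\sum_tH(E_{c,t})=o(n)$.

For a realization of $O'$, let $D$ be $n$ minus the conditional entropy of $\mathbf A_c$. Since $O$ holds $o(n)$ bits on average, $\mathbb ED=o(n)$. The terms with $\sigma_c(t)=t$ are now conditional entropies of single bits, and they fall short of $1$ by at most $D$ in total. The other pairs $\{t,\sigma_c^{-1}(t)\}$ split into three matchings, and each matching contributes at most $D$. Therefore, uniformly in $\rho$,

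$$\frac{\partial\eta_\rho}{\partial\rho}=\sum_c\alpha_c\,\mathbb E\operatorname{fix}(\sigma_c)+o(1)=\mathbb Ef(\sigma)-\alpha_0+o(1).$$

By Lemma 1 and Step 3, the right side is at least $\lambda-\alpha_0-o(1)$. Integrating over $[0,r]$ and adding (10) gives (7). This proves (b) and completes the proof of Theorem 2. ∎

## IV. The Less Noisy BC to Within a Constant Factor

The construction above does not apply to less noisy channels, since it hides $A$ from receiver 1 behind shares. For that class we prove an approximation that is uniform in the number of receivers. The exact results of [5] cover three receivers and certain interleavable sequences. Time sharing alone guarantees only a factor of $K$.

**Theorem 3.** *For every $K$ and every $K$-receiver less noisy DM BC $W$,*

$$\mathcal S(W)\subseteq\mathcal C(W)\subseteq\tfrac52\,\mathcal S(W).$$

*Proof.* For a less noisy channel the minimum in (3) is attained at $j=k$. The region $\mathcal S(W)$ is closed, convex and downward closed, so it suffices to compare weighted sums. Fix weights $w_k\ge0$, and let $S^*$ be the maximum of $\sum_kw_kR_k$ over $\mathcal S(W)$. Put $\bar w_k=\max_{j\le k}w_j$, and ignore the receivers with $\bar w_k=0$.

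We use geometric rounding with a random offset, a standard device in approximation algorithms. Draw $\zeta$ uniformly from $[0,1]$, and round each $\bar w_k$ down to a number of the form $3^{i+\zeta}$ with $i$ an integer. The rounded value has mean $2\bar w_k/(3\ln3)$.

Receivers with equal rounded weights form consecutive groups $g=1,\dots,g_0$. Let $v_g$, $M'_g$ and $R'_g$ be the weight, message tuple and total rate of group $g$. Let $k_g$ be its first receiver, and write $Y'_g=Y_{k_g}$. Then $v_g\le w_{k_g}$ and $v_{g+1}\ge3v_g$.

Put $Z_g=(Y'_g,\dots,Y'_{g_0})$, with components drawn independently given $X$, and let $Z_{g_0+1}$ be constant. These outputs form a degraded BC. By Fano's inequality and (2), up to vanishing terms,

$$nR'_g\le I(M'_g;Z_g^n|M'_{g+1},\dots,M'_{g_0}).$$

As in the converse for the degraded BC, take $U_g=(T,M'_g,\dots,M'_{g_0},Z_g^{T-1})$ with $T$ a uniform time index, and $U_{g_0+1}=T$. This gives

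$$R'_g\le I(U_g;Z_g|U_{g+1})=\sum_{j\ge g}I(U_g;Y'_j|U_{g+1},Z_{j+1}).\tag{14}$$

Fix $i\ge0$ and consider the terms of (14) with $j-g=i$. Let $\hat Z$ be a fresh copy of the outputs given $X$, and put $\hat U_j=(U_{j-i},\hat Z_j)$ for $j>i$. These variables are nested, so they form a valid superposition chain. Assigning layer $j$ to receiver $k_j$ gives it the rate

$$I(\hat U_j;Y'_j|\hat U_{j+1})\ge I(U_{j-i};Y'_j|U_{j-i+1},Z_{j+1}).$$

So the terms with $j-g=i$, weighted by $v_j$, total at most $S^*$. Since $v_g\le3^{-i}v_j$, we obtain

$$\sum_gv_gR'_g\le\sum_{i\ge0}3^{-i}S^*=\tfrac32S^*.$$

Averaging over $\zeta$ yields $\sum_kw_kR_k\le\frac94(\ln3)\,S^*\le\frac52S^*$. ∎

## V. Conclusion

We have shown that the capacity region of the more capable DM BC becomes uncomputable as soon as there are three receivers. The top-down approach of [13], [14] uses a combination network to certify that an inner bound is strong. With randomly switched links, a related network shows that no computable inner bound is tight for this class. For the less noisy order, superposition coding loses at most a constant factor, however many receivers there are.

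The alphabets of our channels grow with the Turing machine, so Theorem 1 does not exclude formulas for small alphabets. We also do not determine the best constant in Theorem 3, or whether the less noisy capacity region is computable.

## Appendix A: Proof of Lemma 1

Start from the test of Fact 1. Add a generator $y_w$ for each $w\in\mathsf W$ and a generator $z_P$ for each $P\in\mathsf P$.

At a given point, let $D(g)$ be $1$ if the word $g$ moves the point and $0$ otherwise. Put $\omega(g,g')=D(g)+D(g')-D(gg')$. Then $\omega\ge0$, with equality exactly when at least one of $g,g'$ fixes the point. Let $f_0$ be the average over points of the nonnegative integer

$$\sum_{w\in\mathsf W}\big[\omega(y_w,w)+1-D(y_ww)\big]+\sum_{P\in\mathsf P}\Big[\sum_{w\in P}\omega(z_P,w)+\sum_{w\in\mathsf W\setminus P}\omega(z_P,y_w)\Big]+1-D\Big(\prod_Pz_P\Big).$$

Suppose that this integer vanishes at a point. By the first sum, exactly one of $y_w$ and $w$ moves the point, for each $w$. By the last term, some $z_P$ moves it. By the middle sum, the words of $\mathsf W$ that fix it are exactly those in $P$. So the point passes, and $f_0$ is at least the fraction of failing points.

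Conversely, take any action of the original generators and double its set by attaching a sign to each point. Let $y_w$ flip the sign exactly where $w$ fixes the point. Let $z_P$ flip it exactly where the set of fixing words is $P$. Then $f_0$ equals the fraction of failing points.

Write $f_0=\beta_0+\sum_g\beta_g\operatorname{fix}(g)$ with integer coefficients, and put $L=\sum_g|\beta_g|$. Pad each word $g$ by inserting two fresh *idle* letters between consecutive letters.

The colors are the generators, the idle letters, and fresh *chain colors* $c_0,\dots,c_k$ for each padded word of length $k$. The color $c_0$ also counts as idle. If the $j$th letter applied is $s$, include the triple $(c_{j-1},s,c_j)$. If it is $s^{-1}$, include $(c_j,s,c_{j-1})$. Writing $c(g)$ for the last chain color of $g$, define

$$f(\sigma)=\beta_0+\sum_g\beta_g\operatorname{fix}(\sigma_{c(g)})+L\sum_{i\text{ idle}}\big[1-\operatorname{fix}(\sigma_i)\big].$$

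The permutation $\sigma_{c(g)}$ differs from the evaluation of $g$ on at most a fraction $\operatorname{err}(\sigma)+\sum_i[1-\operatorname{fix}(\sigma_i)]$ of the points. Hence $f\ge f_0-L\operatorname{err}$. If the idle colors are the identity and the chain colors are the partial products, then $\operatorname{err}=0$ and $f=f_0$. Both claims of the lemma now follow from Fact 1.

It remains to check the conditions on $\Gamma$. Two triples meet only if they are consecutive in a chain or have the same letter. By the padding, triples with the same letter lie in different chains or are at least three steps apart. So no two triples share two colors.

A triangle that is not a triple would give three triples meeting pairwise in three distinct colors. Each triple has only one letter, so at least two of these colors are chain colors. The three triples are then consecutive in a chain. But the first and third of three consecutive triples are disjoint, a contradiction. ∎

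## Appendix B: Proof of Lemma 2

Condition on a realization of $\Omega$, and consider only unretained indices. The retained ones contribute nothing to (12). Put $a_s=(-1)^{A_s}$, $b_t=(-1)^{B_t}$ and $k_{st}=\operatorname{Cov}(a_s,b_t)$, and let

$$\xi=\sum_{s\ne s'}\operatorname{Cov}(a_s,a_{s'})^2+\sum_{t\ne t'}\operatorname{Cov}(b_t,b_{t'})^2.$$

Below, $\mathbb E$ averages over $\Omega$, and a bar denotes a conditional mean. The noise multiplies covariances by $1/4$, so (12) and Pinsker's inequality give $\mathbb E\xi=o(n)$.

Call $s$ *bad* if $\sum_{s'\ne s}\operatorname{Cov}(a_s,a_{s'})^2\ge0.16$, and put $w_s=|\bar a_s|+\mathbf 1[s\text{ bad}]$. Define bad $t$ and $w'_t$ in the same way from the $b_t$. By (13), Pinsker's inequality and the bound on $\xi$, both $\mathbb E\sum_sw_s^2$ and $\mathbb E\sum_tw_t'^2$ are $o(n)$.

View the centered variables as vectors in $L^2$. Applying the Cauchy–Schwarz inequality to $\sum_sw_s\,a_s\otimes a_s$ and $\sum_tb_t\otimes b_t$ gives

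$$\sum_{s,t}w_sk_{st}^2\le\Big(\sum_sw_s^2+4\xi\Big)^{1/2}(n+\xi)^{1/2}.$$

With unit weights, the same argument gives $\sum_{s,t}k_{st}^2\le n+\xi$. Hence

$$\mathbb E\sum_{s,t}k_{st}^2\le n+o(n),\qquad\mathbb E\sum_{s,t}(w_s+w'_t)k_{st}^2=o(n).\tag{15}$$

By Taylor's formula, two $\pm1$ variables with marginals $\pi,\pi'$ and covariance $z$ have mutual information

$$\frac{z^2}{16\ln2}\int_0^1\sum_{x,y=\pm1}\frac{1-\tau}{\pi(x)\pi'(y)+\tau zxy/4}\,d\tau .$$

For $(\tilde A_s,\tilde B_t)$ we have $z=k_{st}/4$, and the noise keeps all denominators at least $1/16$. They remain so if the marginals are replaced by uniform ones. That replacement therefore changes the value by $O((w_s+w'_t)k_{st}^2)$.

With uniform marginals the value is $1-h(\frac12-\frac k8)$. This is a power series in $k^2$ with positive coefficients and no constant term, and it equals $\gamma$ at $k^2=1$. If $\beta>0$ is its coefficient of $k^4$, it is at most $\gamma k^2-\beta k^2(1-k^2)$. Summing, and comparing (12) with (15), we obtain

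$$\mathbb E\sum_{s,t}k_{st}^2=n-o(n),\qquad\mathbb E\sum_{s,t}k_{st}^2(1-k_{st}^2)=o(n).\tag{16}$$

Let $\mathsf M$ be the set of pairs with $|k_{st}|\ge0.9$ and neither index bad. By (15) and (16), $\mathbb E\sum_{\mathsf M}k_{st}^2=n-o(n)$.

We show that $\mathsf M$ is a matching. Suppose that $(s,t)$ and $(s',t)$ both lie in $\mathsf M$, with $s\ne s'$. Then $a_s$ and $a_{s'}$ have variances at least $0.81$. For suitable signs, $a_s\pm b_t$ and $a_{s'}\pm b_t$ have variances at most $0.2$, so one of $a_s\pm a_{s'}$ has variance at most $0.8$. Thus $|\operatorname{Cov}(a_s,a_{s'})|\ge0.41$, which makes $s$ bad, a contradiction. The other side is symmetric.

Extend $\mathsf M$ to a permutation $\sigma_c$. For $(s,t)\in\mathsf M$, choose $\kappa_{c,s}$ so that $(-1)^{\kappa_{c,s}}$ is the sign of $k_{st}$, and set the other $\kappa_{c,s}$ to zero. Since

$$|k_{st}|\le\sqrt{(1-\bar a_s^2)(1-\bar b_t^2)}\le1-|\bar a_s\bar b_t|,$$

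the conditional probability that $E_{c,s}=1$ is at most $1-|k_{st}|\le1-k_{st}^2$. The expected weight of the errors is therefore at most $n-\mathbb E\sum_{\mathsf M}k_{st}^2=o(n)$. ∎
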